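\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\sd}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}
\title{Renewal approach to analyticity of the one-dimensional Riesz gas: the long-range regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the free energy of the one-dimensional Riesz gas with exponent $0<s<1$ is real analytic at every positive temperature. The interaction is not integrable in this regime, and the classical one-dimensional theory does not apply. We cut the sequence of gaps at stopping times and measure each block relative to the screening cloud of the preceding ones. This turns the gas into a small perturbation of a renewal process with exponential tails, for which complex temperatures are handled by a fixed point argument. No assumption of high or low temperature is made.
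\end{abstract}
\keywords{Riesz gas, free energy, absence of phase transition, screening, renewal theory.}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The Riesz gas is a system of particles that repel through the potential $|x|^{-s}$ in a uniform neutralizing background; see \cite{Lew,Ser} for surveys. On the line it interpolates between the log-gas ($s=0$) and gases with integrable interaction ($s>1$). For $s>0$ it is expected to remain a fluid at all temperatures \cite{Lew,Lel}. When $0<s<1$ the interaction is not integrable and the correlations decay only polynomially, so that neither transfer operators nor the usual cluster expansions are available. In this article we show that the gas has no thermodynamic phase transition, of any order, in this regime.

\subsection{Main result}
Fix $0<s<1$. The periodic Riesz potential on the circle of length $N$ is given in terms of the Hurwitz zeta function by $g_N(x)=N^{-s}\big(\zeta(s,x/N)+\zeta(s,1-x/N)\big)$ for $0<x<N$. Put
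\[
\mathcal Z_N(\beta)=\frac1{N!}\int_{(\mathbb R/N\mathbb Z)^N}e^{-\beta\sum_{i<j}g_N(x_i-x_j)}dx,\qquad f(\beta)=\lim_{N\to\infty}\frac1N\log\mathcal Z_N(\beta).
\]
The limit is known to exist \cite{LS17,Lew}; a proof is included below.

\begin{theo}[Main theorem]\label{th:main}
For every $s\in(0,1)$, the function $f$ is real analytic on $(0,\infty)$.
\end{theo}

In particular the mean energy and the specific heat are analytic. By homogeneity, the free energy is jointly analytic in the temperature and the density.

The proof combines two methods. Convexity shows that a positive proportion of irregular sites has a cost linear in the volume. A stopping time construction then cuts the configuration into blocks. Each gap is divided by the value that the harmonic approximation predicts from the earlier blocks, and this removes the non-summable part of the interaction. What remains is small for non-adjacent blocks and bounded for typical adjacent ones.

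\subsection{Relation to the work of Dobrushin and Boursier}
Dobrushin \cite{Dob} and Cassandro--Olivieri \cite{CO} proved analyticity at all temperatures for one-dimensional systems in which the interaction between two half-lines is finite. For power laws this means $s>2$, the range in which Papangelou \cite{Pap} excluded phase transitions for the Riesz gas. The cases $s=-1$ \cite{Kun} and $s=0$ are exactly solvable.

For $0<s<1$, the closest results are due to Boursier. She proved rigidity and central limit theorems \cite{Bou1}, the decay of gap correlations with the sharp exponent $2-s$, and the convergence of the microscopic point process \cite{Bou2}. Dereudre and Vasseur \cite{DV} obtained the DLR equations. These results do not give analyticity, which amounts to a bound on all the cumulants of the energy. To our knowledge it was open.

Several of our tools come from earlier work. Convexity in the gap variables is central in \cite{Bou1,Bou2}, and Pei \cite{Pei} combines it with electrical flows for $-1<s<0$. Screening and the transport of particles are standard for Coulomb and Riesz gases \cite{LS17,Ser}. The filter of Section~\ref{sec:filter} is fractional differencing \cite{Hos}. Huang \cite{Hua} cuts a drifted Brownian motion at stopping times and pays for a complex weight with an exponential moment of the increments; we treat complex temperatures in this way. Renewal structures also give analyticity in Ornstein--Zernike theory \cite{CIV,DG}.

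\subsection{Motivations from the phase diagram}
The pair correlation of the log-gas changes its behavior at a finite temperature, and Lelotte \cite[Remark 1]{Lel} asks whether a transition of this kind survives for $s>0$. Theorem~\ref{th:main} shows that for $0<s<1$ no such transition can be visible in the free energy. Regularity of the free energy also appears as a hypothesis in fluctuation results for Riesz gases, for instance in \cite{PS}.

\section{Preliminaries}
\emph{Notations.} A \emph{bond} is an interval of integers $I=(i,j]$, and $r=|I|$ is its length. For a sequence $x$ we write $x(I)=\sum_{k\in I}x_k$ and $\nabla x_k=x_{k+1}-x_k$. Gaps are denoted by $y_k>0$, and we set $\eta=y-1$ and $u_k=\eta((0,k])$. A non-periodic sequence indexed by positive integers is extended by $y_k=1$ for $k\le0$. We put
\[
d=\frac{1-s}2,\qquad \Lambda^*=\Lambda^{1/(2-s)}.
\]

\subsection{Gap variables}
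Let $w(t)=t^{-s}-1+s(t-1)\ge0$ and
\[
W_r(Y)=r^{-s}w(Y/r),\qquad W_I=W_r(y(I)),\qquad D(Y|\Pi)=\Pi^{-s}w(Y/\Pi).
\]
Then $W_r(Y)=W_r(\Pi)+W_r'(\Pi)(Y-\Pi)+D(Y|\Pi)$. We will use the elementary bounds
\begin{align}
|Y-\Pi|&\le C\big(\Pi^{1+s/2}D(Y|\Pi)^{1/2}+\Pi^{1+s}D(Y|\Pi)\big),\label{eq:breg}\\
|w(t(1+z))-w(t)|&\le C\big(|z|w(t)+|z|w(t)^{1/2}+|z|^2\big),\label{eq:dil}
\end{align}
valid for $Y,\Pi,t>0$ and complex $|z|\le1/2$. For an interval $A$ put $\cH(A)=\sum_{I\subset A}W_I$. Let $\cH^R(A)$ be the same sum restricted to $r\le R$, and let $\cH_N=\cH((-\infty,N])$.

For $N$-periodic gaps with $y((0,N])=N$ and $R\le\infty$, let $H_R=\sum_{i=1}^N\sum_{r\le R}W_{(i,i+r]}$. Let $Z_{N,R}=\int e^{-\beta H_R}dy_1\cdots dy_{N-1}$, and let $\mu_{N,R}$ be the corresponding probability measure. The linear terms of $w$ cancel in $H_R$, and summing over periods gives
\[
H_\infty=\sum_{i<j}g_N(x_i-x_j)-N\zeta(s)(1-N^{-s}).
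\]
It therefore suffices to study $F(\beta)=\lim N^{-1}\log Z_{N,\infty}=f(\beta)+\beta\zeta(s)$.

\subsection{Fractional filter}\label{sec:filter}
Let $(Bx)_k=x_{k-1}$ and $K=(1-B)^{-d}=\sum_{j\ge0}K_jB^j$, with $K_j=0$ for $j<0$. The $K_j$, $j\ge0$, are positive and decreasing, and $|\nabla^pK_j|\le C_pj^{d-1-p}$. The coefficients $a_j$ of $K^{-1}$ sum to zero. For $j\ge1$ the sequences $-a_j$ and $\nabla a_j$ are positive and decreasing, of orders $j^{-1-d}$ and $j^{-2-d}$. If $x$ vanishes on $(-\infty,0]$, summation by parts gives
\begin{equation}\label{eq:tails}
(Kx)((b-l,b])=-\sum_{m\ge1}k_l(m)\,x((b-m,b]),\qquad k_l(m)=K_m-K_{m-l}.
\end{equation}
Here $\|k_l\|_1\le Cl^d$, and $|\nabla^pk_l(m)|\le C_p\,l\,m^{d-2-p}$ for $m\ge2l$.

Set
\[
J_r=s(s+1)\frac{\Gamma(r-\frac{1+s}2)}{\Gamma(r+\frac{3+s}2)}=W_r''(r)+O(r^{-3-s}).
\]
The $-J_r$ are proportional to the Fourier coefficients of $|1-e^{i\theta}|^{1+s}$. By Plancherel,
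\[
Q(x):=\tfrac12\sum_IJ_r\,x(I)^2=c_s\sum_k(Kx)_k^2 .
\]
For $x$ given on $(0,b]$, its \emph{screened extension} is $x^\sharp=K^{-1}(\one_{(0,b]}Kx)$. It agrees with $x$ up to $b$, has total sum zero, and minimizes $Q$ among all extensions. Put $\cV_b(x)=\frac12\sum_{\max I>b}J_rx^\sharp(I)^2$. Comparison with the extension by zero gives, also for complex $x$,
\begin{equation}\label{eq:V}
|\cV_b(x)|\le C\sum_{l\ge1}l^{-1-s}|x((b-l,b])|^2 .
\end{equation}

\subsection{Convexity inequalities}
The measure $\mu=\mu_{N,R}$, $R<\infty$, is log-concave. We use three classical facts.

First, if a function $\varphi$ has differential $v\mapsto\sum_{r\le R}\theta_Iv(I)$, then the Brascamp--Lieb inequality \cite{BL} gives
\begin{equation}\label{eq:BL}
\operatorname{Var}_\mu\varphi\le C\,\E_\mu\sum_I\theta_I^2\,y(I)^{2+s}.
\end{equation}

Second, for convex $V$ and $\mu\propto e^{-V}$, any law $\nu$ can be coupled with $\mu$ so that the mean of $V(y)-V(y^\circ)-\nabla V(y^\circ)\cdot(y-y^\circ)$, where $y^\circ\sim\mu$ and $y\sim\nu$, is at most the relative entropy $\operatorname{Ent}(\nu|\mu)$; see \cite{BoL} and \cite[Proposition 1]{CE}. This extends to our singular potential by replacing $w$ near zero with a tangent line and passing to the limit. Thus
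\begin{equation}\label{eq:transport}
\beta\,\E\sum_{i=1}^N\sum_{r\le R}D\big(y((i,i+r])\,\big|\,y^\circ((i,i+r])\big)\le\operatorname{Ent}(\nu|\mu).
\end{equation}

Third, a real log-concave variable $t$ of standard deviation $\varsigma$ has density at most $C\varsigma^{-1}e^{-c|t-\E t|/\varsigma}$ \cite{LV}. If moreover $t>0$ and $\E t=1$, then $\varsigma\le C$, and since $s<1$,
\begin{equation}\label{eq:lc}
\|t-1\|_q\le C_q\varsigma,\qquad \E w(t)\le C\varsigma^2 .
\end{equation}

\subsection{Finite-range gas}
The next three lemmas are proved in Appendix~\ref{app:range}. Their constants are locally uniform in $\beta$.

\begin{lemm}[Rigidity]\label{lem:rig}
Let $8\le R\le N/4$ and $e_{N,R}=\E H_R/N$. Under $\mu_{N,R}$, for every bond and every $q<\infty$,
\[
\|\eta(I)\|_q^2\le C_q\,r^s\max(1,r/R)^{1-s},\qquad \E W_I\le Cr^{-2}\max(1,r/R)^{1-s}.
\]
Moreover $\|\cH^R(I)-e_{N,R}\,r\|_q\le C_q\sqrt r$ for $r\le N$, and $\operatorname{Var}H_R\le CN$.
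\end{lemm}

We call $y\in(0,\infty)^N$ \emph{tame} if $\max_{k\le N}|u_k|\le N^{1-d/2}$.

\begin{lemm}[Completion]\label{lem:comp}
Fix $R$, and let $N^{1-d/4}\le m\le2N^{1-d/4}$. Every tame $y$ can be completed by $m$ gaps to a periodic configuration of $N+m$ gaps with $H_R\le\cH^R((0,N])+o(N)$. The $m-1$ free new gaps can be chosen arbitrarily in a cube of volume $e^{-o(N)}$.
\end{lemm}

\begin{lemm}[Free energy]\label{lem:free}
The limit $F$ exists and has a locally Lipschitz derivative. Moreover:
\begin{enumerate}
\item For fixed $R$ and large $N$, $|N^{-1}\log Z_{N,R}-F|\le C/R$ and $|e_{N,R}+F'|\le C/\sqrt R$.
\item $\int_{\rm tame}e^{-\beta\cH_N}dy\le e^{NF+o(N)}$.
\item For every $\delta>0$ there are a random sequence $(y_k)_{k\ge1}$ and numbers $h$ and $e\le C$, with $h-\beta e\ge F-\delta$, such that the following holds with probability tending to one. The vector $(y_1,\dots,y_N)$ is tame, its density at this point is at most $e^{-hN}$, and $\cH_N+\cV_N(\eta)\le eN$. This remains true if the sequence is preceded by a uniform point of a fixed compact subset of $(0,\infty)^M$ of positive measure.
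\end{enumerate}
\end{lemm}

\subsection{Perturbed renewal processes}
Let $\mathsf X$ be a separable real Banach space and let $\Gamma\ge1$. A \emph{series} $G$ is a family of bounded $p$-linear maps $G_{\mathbf n}$ on $\mathsf X$, indexed by $\mathbf n\in\{1,2,\dots\}^p$ with $p\ge0$, such that $\|G\|_\Gamma=\sum_{\mathbf n}\Gamma^p\|G_{\mathbf n}\|<\infty$. A \emph{history} is a sequence $z=(z_1,z_2,\dots)$ in $\mathsf X$ with $\|z_n\|\le\Gamma$, and we set $G(z)=\sum_{\mathbf n}G_{\mathbf n}[z_{n_1},\dots,z_{n_p}]$. Complex-valued series form a Banach algebra under concatenation of indices, and evaluation is multiplicative.

\begin{lemm}[Analytic perturbation]\label{lem:renew}
For every $\gamma>0$ there are $\Gamma,\delta>0$ with the following property. Consider a random triple $(\tau,\Theta,\Phi)$ where:
\begin{itemize}
\item $\tau\ge1$ is an integer with $\E[e^{\gamma\tau};\tau\ge2]\le1$;
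\item $\Theta_1,\dots,\Theta_\tau$ are $\mathsf X$-valued series with $\|\Theta_i\|_\Gamma\le1$;
\item $\Phi_\beta$ is a complex series with $\|\Phi_\beta\|_\Gamma\le\delta\tau$, holomorphic for $\beta$ in a disc centered on $\mathbb R$, and real for real $\beta$.
\end{itemize}
Put $Tz=(\Theta_1(z),\dots,\Theta_\tau(z),z_1,z_2,\dots)$. Take independent copies of the triple, and set $z^0=0$ and $z^i=T^{(i)}z^{i-1}$. Then
\[
\limsup_{n\to\infty}\frac1n\log\sum_{k\ge1}\E\Big[e^{\sum_{i\le k}\Phi^{(i)}_\beta(z^{i-1})};\ \tau^{(1)}+\dots+\tau^{(k)}=n\Big]
\]
is a real analytic function of the real parameter $\beta$ in the disc.
\end{lemm}
The proof is in Appendix~\ref{app:renew}.

\section{Block study: setup and regularization}
We state here the two results from which Theorem~\ref{th:main} follows. They are proved in Sections~\ref{sec:convex} and~\ref{sec:stop}.

\subsection{Setup and notations}
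Fix $\beta_0>0$, and write $F_0=F(\beta_0)$ and $\bar e=-F'(\beta_0)$. Set
\[
\kappa=d-d^2/2,\qquad \eps=sd^2/100,\qquad \chi=d-\kappa-\eps>3\eps .
\]
Let $M$ be a large integer. The multiples of $M$ are \emph{grid points}, and the intervals $((n-1)M,nM]$ are \emph{cells}. Constants $C,c$ may depend on $s$, $\beta_0$ and the constants already fixed, but never on $M$ or $N$. The parameter $M$ is always assumed large enough, and $N\to\infty$ at fixed $M$. Define
\begin{align*}
\lambda(m)&=m\min(m,M)^{2\eps-1},&\rho(m)&=m^{s/2}\lambda(m)^{1/2},\\
\phi(m)&=m^d\rho(m)=m\min(m,M)^{\eps-1/2},&\vt_m&=m^{-\kappa}\min(m,M)^{-1/2}.
\end{align*}
Each of $\lambda,\rho,\phi$ is increasing, decreases after division by $m$, and satisfies $\sum_{j\le m}\rho(j)/j\le C\rho(m)$ or its analogue. Also $\lambda(m)^*\le\rho(m)\le m^{1-d}$ and $\rho(m)\le m\vt_m$, and
\begin{equation}\label{eq:gain}
\rho(m)\le CM^{-\chi}m\vt_m\qquad(m\ge M/2).
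\end{equation}

We say that $y$ is \emph{$\Lambda$-regular} on an interval $A$ if
\begin{align}
|\eta(I)|&\le r^{s/2}\Lambda^{1/2}+\Lambda^*\quad\text{for all }I\subset A,\label{R1}\\
\big|\cH(A)-\bar e\,|A\cap(0,\infty)|\big|&\le\sqrt{|A|\Lambda}+\Lambda .\label{R2}
\end{align}

\subsection{Good sites: convexity method}
\begin{defi}[Good points]
Let $y\in(0,\infty)^N$ and $\xi=K\eta$. A grid point $0<t\le N/100$ is \emph{good} if:
\begin{itemize}
\item $|\xi((t-l,t])|\le C_0\phi(l)$ for all $l\le t$;
\item for all $m\le4t$, $y$ is $C_0\lambda(m)$-regular on every subinterval of $(t-m,t+m]$.
\end{itemize}
Let $\mathcal B_N$ be the set of tame $y$ for which more than a tenth of these grid points are not good.
\end{defi}

\begin{theo}[Cost of irregular sites]\label{th:good}
One can choose $C_0\ge1$, independent of $M$, so that for $N=nM$ large,
\[
\int_{\mathcal B_N}e^{-\beta_0\cH_N}dy\le e^{NF_0-n}.
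\]
\end{theo}

\subsection{Blocks: stopping time method}
Constants $C_1,C_2,L,C_3$ will be chosen in this order. A \emph{word} is an element $\tilde y\in(0,\infty)^b$, where $b$ is a multiple of $M$. Quantities with a tilde are computed from $\tilde y$.

\begin{defi}[Blocks]
A word is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $|(K\tilde\eta)((b-l,b])|\le C_1\phi(l)$ for all $l\le b$;
\item[(A2)] $|\tilde\eta((b-l,b])|\le C_2\rho(l)$ for all $l\le b$, and $\tilde y_b\ge1/C_2$;
\item[(A3)] $\tilde y$ is $C_3\lambda(b)$-regular on $(0,j]$ for all $j\le b$, and $\tilde\cH_b\le C_3b$.
\end{enumerate}
A \emph{block} is an admissible word with no admissible proper prefix. It is \emph{calm} if $b=M$ and it is $C_3\lambda(j)$-regular on $(0,j]$ for all $j\le M$.
\end{defi}

We now cut a sequence $y$ into blocks. The point $0$ is a \emph{cut}. The \emph{data} at a cut $t$ are
\[
\sigma_j=(\eta\one_{(0,t]})^\sharp_{t+j},\qquad v_l=\eta((t-l,t])\qquad(j,l\ge1).
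\]
Put $\pi_j=1+\sigma_j\one_{j>L}$ and $\tilde y_j=y_{t+j}/\pi_j$. The next cut is $t+b$, where $b$ is the first multiple of $M$ for which $(\tilde y_1,\dots,\tilde y_b)$ is admissible. We will see that $\pi_j>0$. This gives a bijection between the $y\in(0,\infty)^N$ for which $N$ is a cut and the sequences of blocks of total length $N$. The bijection is triangular, with Jacobian $\prod\pi_j$.

Consider a block $\omega=\tilde y$, placed on $(0,b]$, and possibly complex data. On $(0,b]$ set
\[
y=\pi\tilde y,\qquad q_j=-\sigma_j\one_{j\le L},\qquad x=\eta-\sigma=\pi\tilde\eta+q .
\]
Let $x,q,\tilde\eta$ vanish on $(-\infty,0]$, and put $y((-l,j])=l+v_l+y((0,j])$. With $p=1+s\beta_0\bar e$, define
\begin{align}
\cW&=\sum_{1\le\max I\le b}\Big[W_I-\tfrac12J_r\eta(I)^2+\tfrac12J_rx(I)^2\Big]+\cV_b(x),\label{eq:W}\\
\cS_\beta&=\beta\cW+p\,\eta((0,b])-\sum_{j\le b}\log\pi_j .\notag
\end{align}
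For an actual sequence, $Kx=\xi$ on each block, so that $\eta^\sharp=\sum_\omega x_\omega^\sharp$ and $Q(\eta^\sharp)=\sum_\omega Q(x^\sharp_\omega)$. The terms of \eqref{eq:W} containing $x$ add up to $Q(x^\sharp)$. Therefore, when $N$ is a cut,
\begin{equation}\label{eq:coding}
\prod_\omega e^{-\cS_\beta(\omega)}d\tilde y=e^{-\beta(\cH_N+\cV_N(\eta))-pu_N}dy .
\end{equation}

We write the data as $\sd=(\sd_l)_{l\ge0}$, where $\sd_0=\sigma$ and $\sd_l=v_l/(l\vt_l)$ for $l\geq 1$. The norm of $\sigma$ is
\[
\|\sigma\|=\sup_j\,(|\sigma_j|+j|\nabla\sigma_j|)/\vt_j .
\]
The data at a cut $t$ are the sum of the contributions of the sequences $x^\sharp_\omega$ of the earlier blocks. The contribution of $\omega$ is an affine function of the sequence $\sigma$ received by $\omega$. The \emph{near data} $\sd^0$ are the contribution that the last block would make if it received $\sigma=0$; at $t=0$ they vanish. The \emph{far contribution} of a block is its contribution, minus $\sd^0$ if it is the last block. We number the cells backwards from $t$, starting from $1$.

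\begin{theo}[Screened blocks]\label{th:blocks}
One can choose $C_1,C_2,L,C_3$, independent of $M$, so that the following holds.
\begin{enumerate}
\item At every cut, $|\pi_j-1|\le1/10$, $|\sigma_j|+j|\nabla\sigma_j|\le C\rho(j)/j$ and $|v_l|\le C\rho(l)$.
\item There are $\alpha_{l,n}>0$ with $\sum_n\alpha_{l,n}\le C$ such that, if a block $\omega$ receives an arbitrary $\sigma$, its far contribution to $\sd_l$ has norm at most $M^{-\chi}(1+\|\sigma\|)\sum_{n\in\omega}\alpha_{l,n}$.
\item Every good point is a cut. If $t$ and $t+M$ are good, the block between them is calm.
\item Let $\sd^0$ be any near data and $\omega$ a block of length $b$. On the complex domain $\sup_l\|\sd_l-\sd_l^0\|<c$ we have
\[
\cS_{\beta_0}(\omega;\sd)-\cS_{\beta_0}(\omega;0)=\sum_{l\ge0}\mathcal R_l(\sd_0,\sd_l),
\]
with holomorphic functions $\mathcal R_l$ such that $\sum_l\sup|\mathcal R_l|\le C\lambda(b)$. If $\omega$ is calm, this sum is at most a constant $C_4$. The function $\cW(\omega;\sd)$ has a decomposition of the same form, with bound $Cb$.
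\end{enumerate}
\end{theo}

\section{Block study I: convexity method}\label{sec:convex}
We prove Theorem~\ref{th:good} by contradiction. Suppose that the integral exceeds $e^{NF_0-n}$, and let $y$ have density proportional to $\one_{\mathcal B_N}e^{-\beta_0\cH_N}$. We show that the expected proportion of points that are not good is less than $1/10$.

\subsection{Coupling with the finite-range gas}
Let $\mathcal I$ be the set of bonds $I\subset(0,N]$ with $r\le M$. Complete $y$ as in Lemma~\ref{lem:comp}, with $R=M$ and uniformly chosen new gaps. Let $\nu$ be the resulting law, and let $\mu$ be the gas of range $M$ and of the same size. The entropy of $y$ exceeds $\beta_0\E\cH_N+NF_0-n$. By Lemma~\ref{lem:free}(1),
\[
\operatorname{Ent}(\nu|\mu)+\beta_0\E\sum_{I\notin\mathcal I,\ \max I\le N}W_I\le Cn .
\]
Couple $y$ with $y^\circ\sim\mu$ by \eqref{eq:transport}. Put $Y^\circ_I=y^\circ(I)$ for $I\in\mathcal I$ and $Y_I^\circ=r$ otherwise, and let $c_I=D(y(I)|Y_I^\circ)$. Then
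\begin{equation}\label{eq:cost}
\E\sum_{\max I\le N}c_I\le Cn .
\end{equation}

Convexity degenerates when $Y^\circ_I$ is large, so we need a second cost. For $I\in\mathcal I$ with $I\subset(0,N/2]$ and $Y^\circ_I>M^\eps r$, put $c_I'=Y_I^\circ+y(I)$. For all other bonds put $c'_I=0$. We claim that
\begin{equation}\label{eq:cost2}
\E\sum_Ic'_I\le Cn .
\end{equation}
Let $T=8M^{1/d}$. Suppose that $i\le N/2$ and $y_i\in(T',2T']$, where $T'\ge T$. Then $i$ lies in at least $cT'^2$ bonds of length between $T'/8$ and $T'/4$, and each of them satisfies $W_I\ge cT'^{-1-s}y(I)$. Since $y$ is tame, these bonds end before $N$. Summing over $T'=T,2T,4T,\dots$ gives
\[
\sum_{i\le N/2}y_i\one_{y_i>T}\le CT^{s-1}\sum_{r>M}c_I\le CM^{-2}\sum_I c_I .
\]
Each index lies in at most $M^2$ bonds of $\mathcal I$, and $y(I)\le MT+\sum_{i\in I}y_i\one_{y_i>T}$. By Lemma~\ref{lem:rig}, $\E[(Y_I^\circ+MT)\one_{Y_I^\circ>M^\eps r}]$ decays faster than any power of $M$. This proves \eqref{eq:cost2}.

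\subsection{Low frequencies}
Let $A_m=m^{-1}(1+B+\dots+B^{m-1})$. We claim that
\begin{equation}\label{eq:low}
\E\sum_{i\le N}|(A_M^2\xi)_i|\le Cn\sqrt M .
\end{equation}
We have $A_m^2-A_{2m}^2=\frac14A_m^2(1-B^m)(3+B^m)$ and $\xi=K(1-B)u$. Hence $A_M^2\xi=\sum_{m=M,2M,4M,\dots}\psi_mg_m$, where
\[
\psi_m=\tfrac14m^{-d}(3+B^m)K(1-B^m),\qquad g_m=m^{d-1}A_m(1-B^m)u .
\]
The filters $\psi_m$ are uniformly bounded on $\ell^1$. Their symbols are at most $C\min((m|\theta|)^{1-d},(m|\theta|)^{-d})$ for $|\theta|\le\pi$, so the sum of their squares is bounded.

The number $m^{1-d}g_m(i)$ is the difference of the averages of $u$ over $(i-m,i]$ and $(i-2m,i-m]$. Compare both with the average over $(i-4m,i-3m]$. This uses only bonds $I\subset(i-4m,i]$ with $r>m$. Let $E_m(i)$ be $m^{-1}$ times their total cost $\sum c_I$. Then \eqref{eq:breg} and Cauchy--Schwarz give
\[
|g_m(i)|\le C\big(E_m(i)^{1/2}+E_m(i)\big),\qquad \sum_m\sum_{i\le N}E_m(i)\le C\sum_I c_I .
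\]
Split $g_m$ accordingly, and use Plancherel for the first part and the $\ell^1$ bound for the second. The sum in \eqref{eq:low} is then at most $C(N\sum c_I)^{1/2}+C\sum c_I$, and \eqref{eq:cost} gives the claim.

\subsection{Regularity around a typical point}
Consider the following properties of a grid point $t\le N/100$, where $\mathcal N_m=(t-m,t+m]$.
\begin{enumerate}
\item[(i)] $\sum_{I\subset\mathcal N_m}(c_I+c'_I)\le C'(1+m/M)$ for all $m\le N/4$.
\item[(ii)] For all $m$ and all $I\subset\mathcal N_m\cap(0,N]$, the reference gas satisfies $|\cH^M(I;y^\circ)-\bar er|\le C'(m^\eps\sqrt r+r/\sqrt M)$, and $|\eta^\circ(I)|\le C'm^\eps r^{s/2}$ if $r\le M$.
\item[(iii)] $\sum_{t-m<i\le t}|(A_M^2\xi)_i|\le C'm/\sqrt M$ for all $m\ge M$.
\end{enumerate}
For $C'$ large, independent of $M$, the expected proportion of points violating one of them is less than $1/10$. For (i) and (iii) this follows from \eqref{eq:cost}--\eqref{eq:low} and the Hardy--Littlewood maximal inequality on the sequence of cells. For (ii) it follows from Lemmas~\ref{lem:rig} and~\ref{lem:free}(1), by a union bound with a high moment. It remains to show that (i)--(iii) make $t$ good. Fix $m\le4t$ and write $\lambda=\lambda(m)$, so that $\lambda^*\le m$.

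\emph{Proof of \eqref{R1}.} Let $k\ge\lambda^*$. Take two intervals of about $k$ sites in $\mathcal N_{5m}$, at distance $O(k)$ from each other. The bonds joining them have $|Y^\circ_I-r|\le C\lambda^{1/2}k^{s/2}\le Ck$ by (ii), and total cost at most $C\lambda$ by (i). By \eqref{eq:breg} and Cauchy--Schwarz, the averages of $u$ over the two intervals differ by at most
\[
C(k^{s/2}\lambda^{1/2}+k^{s-1}\lambda)\le Ck^{s/2}\lambda^{1/2}.
\]
Since $i+u_i$ is increasing, $u_i$ lies, up to an error $C\lambda^*$, between its averages over the $\lceil\lambda^*\rceil$ sites to its left and to its right. Chaining over dyadic $k$ from $\lambda^*$ to $r$ gives \eqref{R1} with $\Lambda=C\lambda$.

\emph{Proof of \eqref{R2}.} Let $A\subset\mathcal N_m$. Then
\[
\cH(A)-\cH^M(A\cap(0,N];y^\circ)=\sum_{I\subset A}c_I+\sum_{I\subset A,\ I\in\mathcal I}W_r'(Y_I^\circ)\,(y(I)-Y^\circ_I).
\]
Put $\varkappa=(1+C')\min(m,M)^\eps$. By (ii), a bond with $Y^\circ_I>\varkappa r$ can occur only if $m>M$, and its term in the last sum is then at most $c'_I$. For the other bonds, \eqref{eq:breg} bounds this term by $C(\varkappa\sqrt{W_r(Y_I^\circ)c_I}+\varkappa^2c_I)$. We have $\varkappa^2(1+m/M)\le C\lambda$, $\sum W_r(Y_I^\circ)\le C(|A|+\lambda)$ and $|A|/\sqrt M\le C\sqrt{|A|\lambda}$. So Cauchy--Schwarz and (ii) give \eqref{R2} with $\Lambda=C\lambda$.

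\emph{Partial sums of $\xi$.} By (iii), $|(A_M^3\xi)((t-l,t])|\le Cl/\sqrt M\le C\phi(l)$. By \eqref{R1}, $|\eta((t-k,t])|\le C\rho(k)$ for all $k$. Thus \eqref{eq:tails} bounds the contribution of $(1-A_M^3)\xi$ by
\[
C\sum_k|((1-A_M^3)k_l)(k)|\,\rho(k).
\]
For $k>8\max(l,M)$ the kernel is at most $CMlk^{d-3}$, and these terms sum to at most $C\phi(l)$. For smaller $k$, the part $k_l$ contributes at most $C\phi(l)+Cl\sum_{2l<k\le8\max(l,M)}\phi(k)/k^2\le C\phi(l)$. The part $A_M^3k_l$ has $\ell^1$ norm at most $C\min(l^d,lM^{d-1})$, so it also contributes at most $C\phi(l)$. Hence $t$ is good for a suitable $C_0$, and Theorem~\ref{th:good} is proved. \qed

\section{Block study II: stopping time method}\label{sec:stop}
We prove Theorem~\ref{th:blocks}, with $C_1=2C_0$ and $C_2$ large in terms of $C_1$.

\subsection{Preliminary observation}
\begin{lemm}[Slowly varying multipliers]\label{lem:mult}
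Let $x$ be supported in $(0,b]$, with $b\ge M$. Suppose that $|x((b-l,b])|\le C_2\rho(l)$ and $|(Kx)((b-l,b])|\le C_2\phi(l)$ for all $l\le b$. Let $h=\pi-1$, or let $h=1/\pi-1$ and $|\pi-1|\le1/10$. Then $x'=hx\pm q$ satisfies
\[
|x'((b-l,b])|\le\delta\|\sigma\|\rho(l)(M^{-1/4}+l/b),\qquad |(Kx')((b-l,b])|\le\delta\|\sigma\|\,l\,M^{\eps-1/2},
\]
where $\delta=C(s)C_2L^{-\kappa}$.
\end{lemm}
\begin{proof}
Since $|h_b|\le C\|\sigma\|M^{-1/2-\kappa}$, the sequence $h_bx$ obeys both bounds. The total variation of $h$ on $(b-m,b]$ is at most $C\|\sigma\|L^{-\kappa}m/b$. Summation by parts gives
\[
|((h-h_b)x)((b-m,b])|\le CC_2L^{-\kappa}\|\sigma\|\rho(m)m/b .
\]
Insert this in \eqref{eq:tails}. Each of the ranges $m\le2l$, $2l<m\le b$ and $m>b$ contributes at most $CC_2L^{-\kappa}\|\sigma\|\,l\phi(b)/b$, and $\phi(b)/b=M^{\eps-1/2}$. Finally, $q((b-m,b])$ vanishes for $m\le b-L$ and is at most $L\|\sigma\|$. Hence $|(Kq)((b-l,b])|\le CL\|\sigma\|lb^{d-1}$, and the contributions of $q$ are negligible for large $M$.
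\end{proof}

\subsection{Decay of the screening clouds}
\begin{proof}[Proof of Theorem~\ref{th:blocks}(1) and (2)]
We show by induction that every block satisfies
\begin{equation}\label{eq:ind}
|(Kx)((b-l,b])|\le2C_1\phi(l),\qquad |x((b-l,b])|\le2C_2\rho(l).
\end{equation}
Put $\varpi(j)=j^{-1-d}\min(j,M)^{1/2+\eps}$. Summation by parts and the monotonicity of $a_j$ show that the first bound implies
\[
|x^\sharp_{b+j}|\le2C_1\sum_{l\le b}|a_{j+l-1}|\,(\phi(l)-\phi(l-1)),
\]
and likewise for the gradient. Thus, for $i$ to the right of the block,
\begin{equation}\label{eq:cloud}
|x^\sharp_i|\le CC_1\sum_e\varpi(i-e),\qquad |\nabla x_i^\sharp|\le CC_1\sum_e\frac{\varpi(i-e)}{i-e},
\end{equation}
where $e$ runs over the right endpoints of its cells. Since $\sum_{n\ge0}\varpi(j+nM)\le C\rho(j)/j$, we get the bound on $\sigma$ in (1), with a constant $C(s)C_1$. In particular $\|\sigma\|\le C(s)C_1$. Choose $L$ so large that $\delta\|\sigma\|\le1/10$ and $|\pi-1|\le1/10$ whenever $\|\sigma\|\le C(s)C_1+1$. The next block has $x=\tilde\eta+(\pi-1)\tilde\eta+q$, so it satisfies \eqref{eq:ind} by (A1), (A2) and Lemma~\ref{lem:mult}.

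Next consider the contribution $x^\sharp((t-l,t])$ of a block to $v_l$. There are three cases.
\begin{itemize}
\item If the block ends at or before $t-l$, each of its cells contributes at most $C\sum_{t-l<i\le t}\varpi(i-e)$.
\item If it lies in $(t-l,t]$, we use that $x^\sharp$ has sum zero. Its cell number $n$ contributes at most $C\sum_{i>t}\varpi(i-e)\le C\rho(M)n^{-d}$.
\item The remaining block, if any, contributes at most $C\rho(l)$ by \eqref{eq:ind} and \eqref{eq:cloud}. We charge this to the cell containing $t-l+1$.
\end{itemize}
These bounds depend only on $l$ and on the cell, and their sum over all cells is at most $C\rho(l)$. This proves (1).

For arbitrary $\sigma$, the same estimates hold for the constant part $\tilde\eta$ of $x$, and for its linear part $x'=(\pi-1)\tilde\eta+q$ with an extra factor $\|\sigma\|$. They give (2) for $l\ge M/2$, by \eqref{eq:gain}.

For $1\le l<M/2$, the cell number $n\ge2$ of a block other than the last contributes at most $C(1+\|\sigma\|)l\,n^{-1-d}\rho(M)/M$. The far contribution of the last block is $x'((b-l,b])$. By \eqref{eq:gain} and Lemma~\ref{lem:mult}, both have the required size.

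For $l=0$, use $\varpi(j+(n-1)M)\le CM^{-\chi}n^{-1-d+\kappa}\vt_j$ when $n\ge2$. For $n=1$ only the linear part counts. By the second bound of Lemma~\ref{lem:mult}, its contribution to the data at index $j$ is at most
\[
C\|\sigma\|M^{\eps-1/2}\min(j^{-d},Mj^{-1-d})\le C\|\sigma\|M^{-\chi}\vt_j ,
\]
and the same holds for $j$ times the gradient. This proves (2).
\end{proof}

\subsection{Good points are stopping points}
\begin{proof}[Proof of Theorem~\ref{th:blocks}(3)]
Let $t$ be good and let $t_0$ be the last cut before it. Move the origin to $t_0$, and put $b=t-t_0$ and $h=1/\pi-1$. We must show that the word $\tilde y=(1+h)y$ on $(0,b]$ is admissible.

On $(0,b]$ we have $Kx=\xi$. Also $|x((b-l,b])|\le CC_1\rho(l)$, by \eqref{R1} and the bound on $\sigma$. Since $\tilde\eta=x+hx-q$, Lemma~\ref{lem:mult} gives (A1) and the first part of (A2). The second part follows from \eqref{R2} on the interval $\{t\}$.

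Put $\Lambda_j=\lambda(b)$ in general, and $\Lambda_j=\lambda(j)$ if $t_0$ is good and $b=M$. Write $\Lambda=\Lambda_1$. In both cases $y$ is $C_0\Lambda_j$-regular on $(0,j]$, we have $\lambda(j)\le\Lambda_j\le\Lambda+j^{2\eps}$, and $\cH((0,j])\le C(j+\Lambda)$. We show that $\tilde y$ is $C\Lambda_j$-regular on $(0,j]$; in the second case this also gives calmness.

We have $\tilde\eta=\eta+h\eta+h$, where $h$ has bounded variation and $|h(I)|\le C\rho(r)$. This gives \eqref{R1}. For $I\subset(0,k]$ we have $|\eta(I)|\le C(k+\Lambda^*)$, and $|\nabla h_k|\le C\rho(k)/k^2$. Summation by parts therefore gives
\begin{equation}\label{eq:hy}
|(hy)(I)|\le C(\rho(j)+\Lambda^*)\qquad(I\subset(0,j]).
\end{equation}
For a bond $I\subset(0,b]$ with $\max I=j$, it follows that
\[
|\tilde y(I)/y(I)-1|\le z_j:=C\big(\rho(j)/j+\min(1,\Lambda^*/j)\big).
\]
Indeed, this is immediate if $r\le j/2$ or $j\le C\Lambda^*$, and otherwise $y(I)\ge r/2$. For sums over $I\subset(0,l]$ we have
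\[
\sum r^{-s}z_j^2\le C\Lambda_l,\qquad \sum z_jW_I\le C\Big(\Lambda+\sum_{j\le l}z_j\Big)\le C\big(\Lambda+\sqrt{l\Lambda_l}\big),
\]
the second by summation by parts. Now \eqref{eq:dil} and Cauchy--Schwarz give \eqref{R2} for $\tilde y$.

It remains to bound the energy of the bonds $I=(-l,j]$ with $l\ge1$ and $1\le j\le b$. Take $\Lambda=\lambda(b)\le b$. For $r\le C\Lambda^*$ we have
\begin{equation}\label{eq:cross}
\tilde W_I\le l^{-s}+Cr^{-1-s}\Lambda^*,
\end{equation}
and these terms sum to at most $C\Lambda$. For larger $r$ we have $\tilde W_I\le Cr^{-2-s}\tilde\eta((0,j])^2$, so the terms with $r>2b$ also sum to at most $C\Lambda$. For the remaining ones, $\tilde\eta((0,j])=\eta(I)-v_l+(hy)((0,j])$ and $|\eta(I)|\le Cr$. By (1) and \eqref{eq:hy},
\[
\tilde W_I\le CW_I+Cr^{-2-s}(\rho(r)+\Lambda^*)^2 .
\]
Their sum is at most $C\cH((-2b,b])+C\Lambda\le Cb$, because $t$ is good. Thus (A3) holds for $C_3$ large.
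\end{proof}

\subsection{Screening estimate}
\begin{proof}[Proof of Theorem~\ref{th:blocks}(4)]
Put $\Lambda_j=\lambda(j)$ if the block is calm and $\Lambda_j=\lambda(b)$ otherwise, and write $\Lambda=\Lambda_1$. We have $b/M\le\Lambda$ and $\tilde\cH((0,j])\le C(j+\Lambda)$. The goal is a bound $C\Lambda$. The terms coming from the bonds $(-l,j]$, $l\ge1$, are put in $\mathcal R_l$ and are always bounded one by one. All other terms are put in $\mathcal R_0$.

Let $\theta=(1-s)/(2-s)$. We have $n\vt_n^2=n^{-2\kappa}\max(1,n/M)$, $2\kappa>\theta$, $3\kappa>2d$ and $\kappa>2\eps$. Also $\max(1,n/M)\le n^\theta\Lambda^{1-\theta}$ for $n\le b$. Hence
\begin{equation}\label{eq:sums}
\sum_{n\le b\text{ dyadic}}\Big(\vt_n\Lambda_n\log(2n)+\vt_n\sqrt{n\Lambda_n}+n\vt_n^2\Lambda_n^\theta+n^{2-s}\vt_n^3\Big)\le C\Lambda .
\end{equation}
Summation by parts gives the following consequence.
\begin{itemize}
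\item[$(*)$] If $|h_j|+j|\nabla h_j|\le C\vt_j$ and $|g((0,j])|\le C(\sqrt{j\Lambda_j}+\Lambda_j)$, then the sum of $h_jg_j$ over any subinterval of $(0,b]$ is $O(\Lambda)$.
\end{itemize}

For a bond $I$ with $j=\max I\in(0,b]$, set
\[
\Delta_I=(\pi\tilde\eta)(I),\qquad \Pi_I=y(I)-\Delta_I,\qquad z_I=\Pi_I-r,\qquad D_I=D(y(I)|\Pi_I).
\]
By (A2), the near data satisfy $cl\le l+v_l^0$ and $|v^0_l|\le C\rho(l)$. So on a small enough domain, $y(I)$ and $\Pi_I$ have argument at most $1/5$, with $|y(I)|\asymp\tilde y(I)$, $|\Pi_I|\asymp r$ and $|z_I|\le Cr\vt_{\max(r,j)}$. The bracket in \eqref{eq:W} equals
\begin{equation}\label{eq:four}
D_I+\big[W_r(\Pi_I)-\tfrac12J_rz_I^2\big]+\big[W'_r(\Pi_I)-J_rz_I\big]\Delta_I+J_rq(I)\big(\tfrac12q(I)+\Delta_I\big).
\end{equation}
For zero data it equals $\tilde W_I$.

Call $I$ \emph{deep} if $r\le j/2$, and \emph{shallow} otherwise. There are at most $2r$ shallow bonds of length $r$, and they have $\Lambda_j\le C\Lambda r^{2\eps}$. Call $I$ \emph{short} if $r\le C_*\Lambda_j^*$, and \emph{long} otherwise. Write $t_I=y(I)/\Pi_I$ and $\tilde t_I=\tilde y(I)/r$. By \eqref{R1} and summation by parts, long bonds satisfy
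\[
|\Delta_I|+|\tilde\eta(I)|\le Cr^{s/2}\Lambda_j^{1/2}.
\]
We choose $C_*$ so that $|t_I-1|,|\tilde t_I-1|\le1/2$ for long bonds. Short shallow bonds have $j,r\le C\Lambda^*$. By \eqref{R2} and \eqref{eq:cross},
\begin{equation}\label{eq:ss}
\sum_{\text{short shallow}}(r^{-s}+\tilde W_I)\le C\Lambda .
\end{equation}

\emph{Step 1: the first term of \eqref{eq:four}.} We claim that
\begin{equation}\label{eq:step1}
\sum_I\Big|D_I-\tilde W_I+s(\pi_j-1)\tilde W_I\one_{I\subset(0,b]}\Big|\le C\Lambda .
\end{equation}
For a deep bond, the total variation of $\pi$ on $I$ is at most $o_I=C\vt_jr/j$. The ratio $t_I/\tilde t_I$ is a quotient of two averages of $\pi$ over $I$. If $I$ is short, \eqref{eq:dil} gives
\[
|D_I-\pi_j^{-s}\tilde W_I|\le Co_I(r^{-s}+\tilde W_I).
\]
If $I$ is long, summation by parts gives $|t_I-\tilde t_I|\le Co_Ir^{s/2-1}\Lambda_j^{1/2}$, so the same difference is at most $Co_Ir^{-2}\Lambda_j$. Summing over the deep bonds with $j\asymp n$ gives $C\vt_n\Lambda_n\log(2n)$. Replacing $\pi_j^{-s}$ by $1-s(\pi_j-1)$ adds $C\vt_n^2(n+\Lambda)$. Both are summable by \eqref{eq:sums}.

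For short shallow bonds we have $|D_I|\le C(r^{-s}+\tilde W_I)$, and \eqref{eq:ss} applies. For long shallow bonds put $\kappa'=\min(\kappa,s/3)>2\eps$. Since $|\nabla\pi_k|\le Ck^{-1-\kappa}$, summation by parts gives
\[
|\Delta_I-\tilde\eta(I)|\le C\big(r^{s/2-\kappa'}\Lambda_j^{1/2}+\Lambda^*\big).
\]
The corresponding term of \eqref{eq:step1} is then at most $C(r^{-2-\kappa'}\Lambda_j+r^{-2-s/2}\Lambda_j^{1/2}\Lambda^*)$. Multiplying by $2r$ and summing over $r\ge\Lambda^*$ gives $C\Lambda$. This proves \eqref{eq:step1}.

\emph{Step 2: the other terms of \eqref{eq:four}.} With $n=\max(r,j)$, the second term is $O(r^{-s}\vt_n^3+r^{-1-s}\vt_n^2)$. The sum over $n\le b$ is $O(\Lambda)$ by \eqref{eq:sums}. The sum over $r>b$ is $O(b/M)$, since $s+3\kappa>1$.

The third term equals $(W_r''(r)-J_r)z_I\Delta_I+O(r^{-1-s}\vt_j^2|\Delta_I|)$. For short bonds we use $|\Delta_I|\le Cr(1+r^s\tilde W_I)$, and for long bonds the bound above. The remainders then sum to at most
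\[
C\Lambda+C\sum_{j\le b}\vt_j^2\Lambda_j^\theta+C\sum_{I\subset(0,b]}\vt_j^2\tilde W_I\le C\Lambda .
\]
In the main part, $W_r''(r)-J_r=O(r^{-3-s})$. The shallow bonds of length $r$ contribute $O(r^{-1-s/2+2\eps}\Lambda)$. For the deep bonds of length $r$, apply $(*)$ with $h_j=z_I/r$ and $g_j=\Delta_I/r$. Their contribution is $O(r^{-1-s}\Lambda)$. Both bounds are summable in $r$.

In the fourth term, $q(I)$ is bounded and vanishes for all but $r+L$ bonds of length $r$. These terms sum to at most $C\Lambda\sum_rr^{-1-s/2+2\eps}\le C\Lambda$.

\emph{Step 3: the boundary term.} By Lemma~\ref{lem:mult} and \eqref{eq:V}, both $\cV_b(x)$ and $\cV_b(\tilde\eta)$ are $O(\lambda(b))$. This suffices unless the block is calm. In that case, summation by parts gives
\[
|(x-\tilde\eta)((b-l,b])|\le C\vt_M\rho(l)+C\one_{l>b/2}\le CM^{-s/2}\rho(l),
\]
because $\sum_{k\le M}k^{-1}\vt_k\,\rho(k)\le C$. By \eqref{eq:V} and Cauchy--Schwarz, $|\cV_b(x)-\cV_b(\tilde\eta)|\le CM^{2\eps-s/2}\le C$.

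\emph{Step 4: cancellation.} Put $\Sigma=\sum_{j\le b}(\pi_j-1)$. By \eqref{R2} and $(*)$, we have $\sum_{I\subset(0,b]}(\pi_j-1)\tilde W_I=\bar e\Sigma+O(\Lambda)$. Using $(*)$ and \eqref{eq:sums} once more,
\begin{align*}
\cW(\omega;\sd)-\cW(\omega;0)&=-s\bar e\,\Sigma+O(\Lambda),\\
\eta((0,b])-\tilde\eta((0,b])&=\Sigma+O(\Lambda),\\
\textstyle\sum_j\log\pi_j&=\Sigma+O(\Lambda).
\end{align*}
The coefficient of $\Sigma$ in $\cS_{\beta_0}$ is $-s\beta_0\bar e+p-1=0$, which proves the claim for $\cS_{\beta_0}$. The claim for $\cW$ follows from $|\Sigma|\le b$ and $\cW(\omega;0)=\tilde\cH_b+\cV_b(\tilde\eta)\le Cb$.
\end{proof}

\section{Proof of the main theorem}
Throughout this section $|\beta-\beta_0|<M^{-2}$ and $N=nM$. By Theorem~\ref{th:blocks}(1), for large $N$ every sequence of blocks of total length $N$ is tame. In particular $u_N=o(N)$ in \eqref{eq:coding}.

\subsection{Free energy of the blocks}
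Let $\widehat Z_n(\beta)$ be the total mass of \eqref{eq:coding} over the sequences of blocks with $n$ cells whose first block is calm.

\begin{lemm}\label{lem:ident}
For real $\beta$, $\limsup n^{-1}\log\widehat Z_n(\beta)=MF(\beta)$.
\end{lemm}
\begin{proof}
The upper bound follows from $\cV_N\ge0$ and Lemma~\ref{lem:free}(2). For the lower bound, take the random sequence of Lemma~\ref{lem:free}(3), with $\delta\le M^{-2}$. Then $h-\beta_0e\ge F_0-CM^{-2}$. By Theorem~\ref{th:good},
\[
\mathbb P(\mathcal B_N)\le o(1)+e^{-N(h-\beta_0e)+NF_0-n}\longrightarrow0 .
\]
By Theorem~\ref{th:blocks}(3), calm blocks then occur with positive probability. Hence they form a set of positive Lebesgue measure.

Now precede the random sequence by a uniform point of a compact set of calm blocks of positive measure. Again $\mathbb P(\mathcal B_N)\to0$. So some deterministic grid point $t\in(N/200,N/100]$ is a cut with probability at least $1/2$. Consider the set of $(y_1,\dots,y_t)$ that start with a calm block, end at a cut and satisfy $\cH_t+\cV_t\le et$. It has volume at least $e^{ht}/3$. Therefore $\widehat Z_{t/M}(\beta)\ge e^{t(F(\beta)-\delta)-o(t)}$, and $\delta$ is arbitrary.
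\end{proof}

\subsection{Excursions and histories}
For a block $\omega$ define
\[
k_0=\tfrac12e^{-C_4-\cS_{\beta_0}(\omega;0)}\one_{\omega\text{ calm}},\qquad k=e^{-\cS_{\beta_0}(\omega;\sd^0)} .
\]
Put $\gamma_1=e^{-2C_4}/2$. For calm $\omega$, Theorem~\ref{th:blocks}(4) gives
\begin{equation}\label{eq:doeblin}
\gamma_1\le k_0\,e^{\cS_{\beta_0}(\omega;\sd)}\le1/2
\end{equation}
on the whole real domain. This domain contains the actual data, by Theorem~\ref{th:blocks}(1) and (2).

Split the weight of each block as $e^{-\cS_\beta}=k_0+(e^{-\cS_\beta}-k_0)$, and call the block \emph{marked} when the first term is chosen. An \emph{excursion} is a marked block followed by any number of unmarked ones. Let $\tau$ be its number of cells. Its \emph{reference weight} is the product of $k_0$ for the marked block and of $k-k_0$ for the others. This weight depends only on the excursion. The true weight is the reference weight times $e^{\Phi_\beta}$, where
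\begin{equation}\label{eq:Phi}
\Phi_\beta=\sum_{\omega\text{ unmarked}}\log\Big(1+\frac{k}{k-k_0}\big(e^{\cS_{\beta_0}(\omega;\sd^0)-\cS_\beta(\omega;\sd)}-1\big)\Big).
\end{equation}
For a block that is not calm, the summand is understood as the exponent itself. The total true weight $Z'_n(\beta)$ of the sequences of excursions with $n$ cells is within a constant factor of $\widehat Z_n(\beta)$, for real $\beta$.

To apply Lemma~\ref{lem:renew}, we attach to each cell of a block $\omega$ a family $z=(z^{\rm near},(z^{l,m})_{l\ge0,m\ge1})$, measured in the supremum norm.
\begin{itemize}
\item The entry $z^{\rm near}$ is the sequence $\sd^0_0$ produced by $\omega$, divided by a constant $C_5$ that makes its norm at most $1/2$.
\item For $z^{l,m}$, consider the grid point from which the cell has number $m$. If $\omega$ ends at or before this point, take the far contribution of $\omega$ to $\sd_l$ there and multiply it by $M^{\chi-\eps}/\sum_{m'\in\omega}\alpha_{l,m'}$. Otherwise put $z^{l,m}=0$.
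\end{itemize}
For a given block length these families span a space of finite dimension. So their closed span $\mathsf X$ is separable. If $z_1,z_2,\dots$ are the families of the cells preceding a cut, then
\begin{equation}\label{eq:read}
\sd_0^0=C_5z_1^{\rm near},\qquad \sd_l-\sd_l^0=M^{\eps-\chi}\sum_m\alpha_{l,m}z_m^{l,m}.
\end{equation}

\begin{lemm}\label{lem:series}
Fix $\Gamma\ge1$. For large $M$, the families $\Theta_1,\dots,\Theta_\tau$ of the cells of an excursion and the function $\Phi_\beta$ are series in the preceding history. They satisfy $\|\Theta_i\|_\Gamma\le1$ and $\|\Phi_\beta\|_\Gamma\le\eps_M\tau$, where $\eps_M\to0$ as $M\to\infty$. Moreover $\Phi_\beta$ is holomorphic in $\beta$.
\end{lemm}
\begin{proof}
We argue by induction along the blocks of the excursion. If all earlier families are series of norm at most $\Gamma$, then \eqref{eq:read} gives
\[
\|\sd_l-\sd_l^0\|_\Gamma\le C\Gamma M^{\eps-\chi},\qquad \|\sd_0\|_\Gamma\le C\Gamma .
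\]
The families of the next block are affine in $\sd_0$. By Theorem~\ref{th:blocks}(2), they have norm at most $1/2+C\Gamma M^{-\eps}\le1$.

For an unmarked block, $\sd^0$ is determined by the excursion. Expand each $\mathcal R_l$ in a Taylor series at $\sd^0$. By the Cauchy estimates and polarization, its $m$-linear coefficient has norm at most $C^m\sup|\mathcal R_l|$. Hence
\[
\|\cS_{\beta_0}(\omega;\sd)-\cS_{\beta_0}(\omega;\sd^0)\|_\Gamma\le C\Gamma M^{\eps-\chi}\lambda(b)=C\Gamma M^{3\eps-\chi}\,b/M .
\]
In the same way, $\|(\beta-\beta_0)\cW(\omega;\sd)\|_\Gamma\le CM^{-2}b$. The logarithm in \eqref{eq:Phi} is needed only for calm blocks, where $b=M$ and $k/(k-k_0)\le2$. It therefore multiplies the bound by at most a constant. Since $\chi>3\eps$, the lemma follows.
\end{proof}

\subsection{Renewal theory and conclusion}
We first work at $\beta=\beta_0$. Let $Z_n''$ be the part of $Z'_n$ coming from sequences with no excursion of length one. Given the gaps, the marks are independent, and by \eqref{eq:doeblin} each calm block is marked with probability at least $\gamma_1$.

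Outside $\mathcal B_N$ there are at least $n/600$ disjoint triples of consecutive good points. By Theorem~\ref{th:blocks}(3), each triple delimits two consecutive calm blocks. If both are marked, the first is an excursion of length one. Thus Theorem~\ref{th:good} and Lemma~\ref{lem:free}(2) give
\[
Z_n''\le e^{NF_0+o(n)}\big(e^{-n}+(1-\gamma_1^2)^{n/600}\big)\le e^{n(MF_0-2\gamma)+o(n)},
\]
for some $\gamma>0$ that does not depend on $M$.

Take $\Gamma$ and $\delta$ from Lemma~\ref{lem:renew} for this $\gamma$. Then fix $M$ so large that all previous statements hold and $\eps_M\le\min(\delta,\gamma/2)$. Let $q_m$ be the total reference weight of the excursions of length $m$. Let $\psi$ be the upper exponential growth rate, in $n$, of the total reference weight of the sequences of excursions with $n$ cells.

For such sequences, the true and reference weights differ by a factor at most $e^{\eps_Mn}$. So Lemma~\ref{lem:ident} gives $|\psi-MF_0|\le\eps_M$. The sequences without excursions of length one have generating function $(1-\sum_{m\ge2}q_mX^m)^{-1}$, and the bound on $Z''_n$ yields
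\[
\sum_{m\ge2}q_me^{-m(\psi-\gamma)}\le1 .
\]
In particular $\sum_m q_mX^m$ converges beyond $X=e^{-\psi}$. Since $e^{-\psi}$ is the radius of convergence of $(1-\sum_m q_mX^m)^{-1}$, we get $\sum_mq_me^{-m\psi}=1$.

Thus $e^{-\psi\tau}$ times the reference weight is a probability law on excursions, with $\E[e^{\gamma\tau};\tau\ge2]\le1$. By Lemma~\ref{lem:series}, Lemma~\ref{lem:renew} applies to it. The sum appearing there equals $e^{-\psi n}Z'_n(\beta)$. By Lemma~\ref{lem:ident}, the function $MF(\beta)-\psi$ is therefore real analytic near $\beta_0$. Since $\beta_0$ was arbitrary, Theorem~\ref{th:main} follows. \qed

\begin{rema}[Beyond the range $0<s<1$]
The condition $s<1$ makes the screening clouds summable, and $s>0$ is used in the estimates on the energy of bonds crossing a cut. The proof does not cover $s=0$ or $s=1$, and we have not tracked the width of the complex neighborhood. We have treated only the free energy, and make no claim about the analyticity of correlation functions.
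\end{rema}

\appendix
\section{Some facts on the finite-range gas}\label{app:range}
\begin{proof}[Proof of Lemma~\ref{lem:rig}]
By rotation invariance $\E y(I)=r$, so \eqref{eq:lc} gives $\E y(I)^{2+s}\le Cr^{2+s}$. Take two intervals of about $k$ sites, contained in an interval of $4k\le R$ sites. The difference of the averages of $u$ over them is a combination of $O(k^2)$ bonds with coefficients $O(k^{-2})$. By \eqref{eq:BL} its variance is at most $Ck^s$.

Chaining over dyadic $k$ gives $\operatorname{Var}\eta(I)\le Cr^s$ for $r\le R$. For $R<r\le N$, chain up to $k\asymp R$ and then move through $O(r/R)$ consecutive intervals. Each bond is used a bounded number of times, so \eqref{eq:BL} gives the bound $CrR^{s-1}$. Larger $r$ follow by periodicity. The bounds on $\|\eta(I)\|_q$ and $\E W_I$ now follow from \eqref{eq:lc}. In particular $|\E\cH^R(I)-e_{N,R}r|\le C\log(2r)$.

For $\varphi=\cH^R(I)$, the sum in \eqref{eq:BL} is at most
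\[
\mathcal E=C\varphi+C\sum_{I'\subset I,\ |I'|\le R}|I'|^{-s}\big(|t_{I'}-1|^2+|t_{I'}-1|^3\big),\qquad t_{I'}=y(I')/|I'| .
\]
The last sum has $L^q$ norm at most $C_qr$. Applying \eqref{eq:BL} to $|\varphi-\E\varphi|^q$ gives, by induction on dyadic $q$,
\[
\|\varphi-\E\varphi\|_{2q}^2\le C_q\|\mathcal E\|_q\le C_q(\|\varphi\|_q+r)\le C_qr .
\]
The same argument applies to $H_R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
Choose $m-1$ gaps within $1/(4m)$ of $1-u_N/m$, and let the last gap fix the total length. All new gaps lie in $[1/2,3/2]$. There are $O(mR)$ bonds made only of new gaps, and each has bounded energy. There are $O(R^2)$ bonds containing both old and new gaps, and each has energy $O(N^{1-d/2})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
Jensen's inequality and Lemma~\ref{lem:rig} give
\begin{equation}\label{eq:jensen}
0\le\log Z_{N,R}-\log Z_{N,\infty}\le CN/R .
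\end{equation}
Define $F$ for the moment as an upper limit. It is finite, since the simplex has volume at most $e^N$.

To prove (3), concatenate independent copies of the first $N_1$ gaps of $\mu_{N_1+1,R}$. Each $y(I)$ is log-concave with mean $r$, and satisfies the variance bound of Lemma~\ref{lem:rig}. Hence it also satisfies the bound on $\E W_I$. The mean energy per copy is therefore at most $\E H_R+C\log R+CN_1/R$, while the entropy of a copy is $\log Z_{N_1+1,R}+\beta\E H_R$.

The bonds meeting $(-\infty,0]$, or a fixed prefix, have total expected energy $O(N^{1-s})$. So has $\cV_N$, by \eqref{eq:V}. The marginal densities of a copy are bounded, being log-concave. Claim (3) now follows from the law of large numbers, the ergodic theorem and Kolmogorov's maximal inequality, if $R$ and then $N_1$ are chosen suitably large.

For every fixed $R$, Lemma~\ref{lem:comp} gives
\[
\int_{\rm tame}e^{-\beta\cH_N}dy\le e^{o(N)}Z_{N+m,R}.
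\]
By (3), the left side is at least $e^{N(F-\delta)-o(N)}$. Together with \eqref{eq:jensen}, this proves the existence of the limit, claim (2), and the first bound in (1). Finally, the functions $N^{-1}\log Z_{N,R}$ are convex in $\beta$, with second derivative at most $C$ by Lemma~\ref{lem:rig}. Hence $F'$ is locally Lipschitz, and the second bound in (1) follows from the first by taking difference quotients with step $R^{-1/2}$.
\end{proof}

\section{Analytic perturbation of a renewal process}\label{app:renew}
\begin{proof}[Proof of Lemma~\ref{lem:renew}]
Expectations of series are taken coefficient by coefficient. Let $Sz=(0,z_1,z_2,\dots)$, so that $\|U\circ S\|_\Gamma\le\|U\|_\Gamma$ for every series $U$. Define
\[
\mathcal LU=\sum_{l\ge0}\mathbb P(\tau>l)\,U\circ S^l,\qquad \mathcal TU=\sum_{l\ge0}\big(U\circ S^l\circ T-U\circ S^{l+\tau}\big).
\]
We have $\mathbb P(\tau=1)\ge1-e^{-2\gamma}>0$. So the function $\sum_l\mathbb P(\tau>l)X^l=(1-\E X^\tau)/(1-X)$ has no zero in the closed unit disc. The coefficient sequences allowed by the hypothesis form a compact subset of $\ell^1$. By Wiener's lemma, $\|\mathcal L^{-1}\|\le C_\gamma$.

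A monomial of $U$ with smallest index $n_0$ contributes to $\mathcal TU$ only for those $l$ with $l<n_0\le l+\tau$. In each such contribution, at least one variable, of norm $\Gamma$, is replaced by some $\Theta_i$, of norm at most $1$. Hence
\[
\|\mathcal TU\|_\Gamma\le\tau\|U\|_\Gamma/\Gamma .
\]

Put $G=\Phi_\beta+\mathcal TU-\sum_{l<\tau}U\circ S^l$. The equation $\E e^G=1$ is equivalent to
\[
U=\mathcal L^{-1}\,\E\big[\Phi_\beta+\mathcal TU+(e^G-1-G)\big].
\]
On the ball $\|U\|_\Gamma\le\delta'$ we have $\|G\|_\Gamma\le\tau(\delta+2\delta')$. If $\delta+2\delta'\le\gamma/2$, the right side has norm at most $C_\gamma(\delta+\delta'/\Gamma+(\delta+\delta')^2)$, and its Lipschitz constant is at most $C_\gamma(1/\Gamma+\delta+\delta')$. Choose $\Gamma$ large, then $\delta'$ small, then $\delta$ smaller. The map is then a contraction of the ball. Its fixed point $U_\beta$ is a uniform limit of iterates, so it is holomorphic in $\beta$ and real for real $\beta$.

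Fix a real $\beta$. For a history $z$ supported on its first $n$ entries, put
\[
h(z)=\exp\sum_{l\ge0}\big(U_\beta(S^lz)-U_\beta(0)\big).
\]
A monomial with smallest index $n_0$ contributes for at most $\min(n,n_0)$ values of $l$. By dominated convergence, $\log h(z)=o(n)$ uniformly in such $z$. By construction,
\[
e^{G(z)}=e^{\Phi_\beta(z)-\tau U_\beta(0)}\,h(Tz)/h(z).
\]
Since $\E e^{G(z)}=1$, these weights are the transition densities of a Markov chain of histories. Start it from $z=0$, and let $\pi_n$ be the probability that the total length visits $n$. Then $\pi_n$ equals the sum in the statement multiplied by $e^{-nU_\beta(0)+o(n)}$. We have $\pi_n\le1$ and $\sum_n\pi_n=\infty$, so $\limsup n^{-1}\log\pi_n=0$. The upper limit in the statement is therefore $U_\beta(0)$, which is analytic in $\beta$.
\end{proof}

\end{document}
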